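\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}} \newcommand{\Sp}{\mathbb{S}}
\newcommand{\ls}{\lesssim} \newcommand{\gs}{\gtrsim}
\newcommand{\la}{\langle} \newcommand{\ra}{\rangle}
\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition} \newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Strichartz estimates on $4d$ products and the critical NLS]{Strichartz estimates on $4d$ products with a Euclidean factor and the energy critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55}

\begin{abstract}
Let $M=\R^m\times N$, where $1\le m\le 3$ and $N$ is an arbitrary closed Riemannian manifold of dimension $4-m$. We prove that the defocusing energy critical nonlinear Schr\"odinger equation on $M$ is globally well-posed in the energy space, for data of any size. The proof rests on scale invariant linear and bilinear Strichartz estimates which require no assumption on $N$. As a by-product, the cubic equation on every closed three dimensional manifold has a Lipschitz local flow on bounded subsets of $H^1$.
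\end{abstract}
\maketitle

\section{Introduction and main results}

On a four dimensional Riemannian manifold $(M,g)$ we consider the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=\pm|u|^2u,\qquad u(0)=u_0,
\end{equation}
which is defocusing for the plus sign and focusing for the minus sign. Solutions formally conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int_M\frac12|\nabla u|^2\pm\frac14|u|^4\,dV .
\]
On $\R^4$ the rescaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves both the equation and the energy. The problem is thus energy critical, and the basic question is whether it is well-posed in $H^1(M)$.

In the Euclidean case the local theory comes from the Strichartz estimates, and Ryckman and Visan \cite{RV} proved global existence for all defocusing data. For $f$ of frequency $\lambda$, the estimates that matter here are
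\begin{equation}\label{st}
\|e^{it\Delta}f\|_{L^3_{t,x}}\ls\|f\|_{L^2},\qquad
\|e^{it\Delta}f\|_{L^4_{t,x}}\ls\lambda^{\frac12}\|f\|_{L^2}.
\end{equation}
Burq, G\'erard and Tzvetkov \cite{BGT04} showed that on a closed manifold they persist on time intervals of length $\sim\lambda^{-1}$. Adding up these intervals turns $\lambda^{1/2}$ into $\lambda^{3/4}$, which is too weak for a critical problem. They also showed that on $\Sp^4$ the second bound in \eqref{st} fails on intervals of unit length.

Positive results in the presence of a compact factor have so far relied on an explicit spectrum. Following their work on $\T^3$ \cite{HTT11}, Herr, Tataru and Tzvetkov \cite{HTT14} reduced small data global well-posedness on $\R^m\times\T^{4-m}$ to an $L^4$ estimate for frequency strips, and proved this estimate for $m=2,3$. The cases $m=1$ and $m=0$ were settled by Ionescu and Pausader \cite{IPb} and by Bourgain \cite{B13}; see \cite{KV} for irrational tori. Large data on these flat spaces are treated in \cite{IPb,Yue,Z19,Z21}. The closest earlier result with a curved factor is due to Deng, Zhang and Zhao \cite{DZZ}. Using the representation theory of $\mathrm{SU}(2)$, they obtained global well-posedness for small data on $\R\times\Sp^3$. They leave open the large data problem there, and the small data problem on $\R^2\times\Sp^2$ and $\R\times\T\times\Sp^2$. For general compact factors, small data results were available in anisotropic spaces which do not contain $H^1$, see \cite{TV}.

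We show that a single Euclidean direction suffices, whatever the remaining factor is. From now on
\[
M=\R^m\times N,\qquad 1\le m\le3,
\]
where $N$ is a smooth closed Riemannian manifold of dimension $4-m$. The space $Y^1$ in the following statement is defined in Section~\ref{s2}.

\begin{theorem}\label{thm1}
For every $u_0\in H^1(M)$ the defocusing problem \eqref{nls} has a global solution $u\in C(\R;H^1(M))$ which is locally in time in $Y^1$, and it is unique in this class. Mass and energy are conserved, and $H^s$ regularity persists for all $s\ge1$. For every $T>0$ the map $u_0\mapsto u\in C([-T,T];H^1(M))$ is real analytic, and Lipschitz on bounded sets. The same holds in the focusing case for data in a small ball of $H^1(M)$.
\end{theorem}

When $N$ is a flat torus this contains the unconditional well-posedness results of \cite{HTT14}. It also answers the three questions from \cite{DZZ} mentioned above. For general $N$ it appears to be new even for small data.

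The theorem is deduced from two estimates for the linear flow. We write $L^2_\lambda$ for the functions of frequency $\sim\lambda$, see below. Throughout the paper we set
\[
\kappa=\frac\mu\lambda+\frac1\mu\qquad(\lambda\ge\mu\ge1).
\]

\begin{theorem}\label{thm2}
{\rm(a)} Let $f\in L^2_\lambda$ and let $I$ be an interval with $|I|\le1$. Then $e^{it\Delta}f=u'+u''$ on $I\times M$, where
\[
\|u'\|_{L^3(I\times M)}\ls\|f\|_{L^2},\qquad
\|u''\|_{L^4(I\times M)}\ls|I|^{\frac1{24}}\lambda^{\frac12}\|f\|_{L^2}.
\]
{\rm(b)} If $\lambda\ge\mu$, $f\in L^2_\lambda$ and $g\in L^2_\mu$, then
\[
\|e^{it\Delta}f\;e^{it\Delta}g\|_{L^2([0,1]\times M)}\ls\mu\,\kappa^{\frac1{20}}\|f\|_{L^2}\|g\|_{L^2}.
\]
\end{theorem}

Part (b) has the form of the key bilinear estimate in \cite{HTT14,DZZ}. The exponents $\frac1{24}$ and $\frac1{20}$ have not been optimized. Part (a) takes the place of the $L^p$ estimates with $p<4$, whose absence is singled out in \cite{DZZ} as the obstacle to large data.

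Theorem~\ref{thm2} also has a consequence in dimension three. On a general closed three dimensional manifold, global $H^1$ solutions of the defocusing cubic equation were constructed in \cite{BGT04} by an argument which does not give uniform continuity of the flow. Hani's bilinear estimate \cite{Ha} on such a manifold has the factor $\mu$, but no gain in $\kappa$.

\begin{coro}\label{cor}
Let $N$ be a closed Riemannian manifold of dimension three. For every $A>0$ there is $T>0$ such that the cubic NLS on $N$, with either sign, has a Lipschitz flow from $\{\|u_0\|_{H^1(N)}\le A\}$ to $C([0,T];H^1(N))$.
\end{coro}

The condition $m\ge1$ cannot be removed from these theorems. Indeed, (b) fails on $\Sp^4$, and a $C^3$ flow on $H^1$ would imply the $L^4$ bound in \eqref{st}, see \cite[Remark 2.12]{BGT05}. We do not know what happens if $\R$ is replaced by a circle. In particular $\T\times\Sp^3$ and $\T^2\times\Sp^2$ are not covered.

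In the proof of Theorem~\ref{thm2}, the flow on $N$ is followed only for times $\sim\mu^{-1}$. The interaction between different such time intervals is controlled by dispersion on the line, through a vector valued estimate of Wiener amalgam type, compare \cite{CN}. The gain in $\kappa$ comes from local smoothing, which was used for high--low interactions in \cite{IPa}. In the large data argument we locate a bubble on each interval carrying a fixed amount of a space-time norm, as in \cite{B99}. The norm $Z$, the Euclidean frames and the extinction of profiles are modelled on \cite{IPa,IPb}. The use of weak limits and their scattering data in place of a stability theory follows Kwak \cite{Kw}. We then count the bubbles by Bessel's inequality.

We end the introduction with notation and some known facts. The letters $\lambda,\mu$ denote dyadic numbers $\ge1$, and implicit constants may depend on $M$. Fix an even $\psi\in C_0^\infty(-2,2)$, nonincreasing on $[0,\infty)$ and equal to $1$ on $[-1,1]$. Let
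\[
S_\lambda=\psi(\sqrt{-\Delta_N}/\lambda)\prod_{j=1}^m\psi(D_{x_j}/\lambda),\qquad P_1=S_1,\qquad P_\lambda=S_\lambda-S_{\lambda/2}\quad(\lambda\ge2),
\]
and $u_\lambda=P_\lambda u$. The space $L^2_\lambda\subset L^2(M)$ is the spectral subspace on which $\max(|D_{x_1}|,\dots,|D_{x_m}|,\sqrt{-\Delta_N})$ lies in $[\lambda/2,2\lambda]$, or in $[0,2]$ if $\lambda=1$. It contains the range of $P_\lambda$, and $S_{2\lambda}$ is the identity on it. We also write $M=\R_x\times M'_y$ with $M'=\R^{m-1}\times N$, and denote by $\Delta'$, $S'_\lambda$ the corresponding operators on $M'$.

By \cite[Proposition 2.1]{BGT04}, the kernel of $S_\lambda$ satisfies
\begin{equation}\label{ker}
|S_\lambda(z,z')|\ls_k\lambda^4(1+\lambda d(z,z'))^{-k}\qquad\text{for all }k.
\end{equation}
The same holds for $S'_\lambda$ with $\lambda^3$ in place of $\lambda^4$. This gives the usual Bernstein inequalities. By \cite[Lemma 2.5]{BGT04} there is $c\in(0,1]$ such that $e^{it\Delta_N}\psi^2(\sqrt{-\Delta_N}/\lambda)$ maps $L^1$ to $L^\infty$ with norm $\ls|t|^{-\dim N/2}$ for $|t|\le c/\lambda$. Multiplying kernels and applying \cite{KT}, we get for $|I|\le c/\lambda$
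\begin{align}
\|e^{it\Delta}S_\lambda f\|_{L^3(I\times M)}&\ls\|f\|_{L^2(M)},\label{s4}\\
\|e^{it\Delta'}S'_\lambda f\|_{L^{10/3}(I\times M')}+\|e^{it\Delta'}S'_\lambda f\|_{L^2(I;L^6(M'))}&\ls\|f\|_{L^2(M')}.\label{s3}
\end{align}
For all $t\neq0$, dispersion on the line and Bernstein's inequality on $M'$ give
\begin{equation}\label{decay}
\|e^{it\Delta}S_\lambda^2\|_{L^1\to L^\infty}+\|e^{it\Delta}P_\lambda\|_{L^1\to L^\infty}\ls\lambda^3|t|^{-\frac12}.
\end{equation}
Finally, there is $C_0$ such that for $f_j\in L^2_{\lambda_j}$ with $\lambda_0\ge C_0\max(\lambda_1,\lambda_2,\lambda_3)$,
\begin{equation}\label{orth}
\Big|\int_Mf_0f_1f_2f_3\Big|\ls_k\lambda_0^{-k}\prod_{j=0}^3\|f_j\|_{L^2}\qquad\text{for all }k.
\end{equation}
On $N$ this is \cite[Lemma 2.6]{BGT05} together with Weyl's law; the proof of that lemma does not depend on the dimension. On $M$, only the part of $f_0$ whose frequency on $N$ is at least $\lambda_0/2$ contributes. One applies the estimate on $N$ at each point of $\R^m$ and then uses Bernstein's inequality on $\R^m$.

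\section{Critical function spaces and proof of Theorem~\ref{thm1}}\label{s2}

In this section we assume Theorem~\ref{thm2}. All time intervals $I$ are compact and have length at most one. Norms $\|\cdot\|_p$ are taken over $I\times M$. We use the spaces of bounded quadratic variation from \cite{KoT,HHK,HTT11}.

\begin{definition}
For a right-continuous function $u:I\to L^2(M)$ let
\[
\|u\|_V=\sup_{t\in I}\|u(t)\|_{L^2}+\sup_{t_0<\dots<t_n}\Big(\sum_{k=1}^n\|e^{-it_k\Delta}u(t_k)-e^{-it_{k-1}\Delta}u(t_{k-1})\|_{L^2}^2\Big)^{\frac12}.
\]
The space $V_\lambda$ consists of those $u$ with values in $L^2_\lambda$ and $\|u\|_V<\infty$. The Banach space $Y^s=Y^s(I)$ consists of all $u\in C(I;H^s(M))$ with
\[
\|u\|_{Y^s}^2=\sum_\lambda\lambda^{2s}\|u_\lambda\|_V^2<\infty .
\]
We also set $\theta=\frac1{20}$ and
\[
\|u\|_Z^4=\sum_\lambda\lambda^2\|u_\lambda\|_4^4,\qquad [u]=\|u\|_{Y^1}^{1-\theta}\|u\|_Z^\theta .
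\]
\end{definition}

The $Y^s$ norm is subadditive over adjacent intervals, and $\|u\|_Z^4$ is additive. Clearly $\|e^{it\Delta}f\|_{Y^s}\ls\|f\|_{H^s}$. We first transfer Theorem~\ref{thm2} to these spaces.

\begin{lemma}\label{transfer}
Let $u\in V_\lambda$ and $v\in V_\mu$ with $\mu\le\lambda$. Then
\begin{align}
\|u\|_4&\ls|I|^{\frac1{24}}\lambda^{\frac12}\|u\|_V+\|u\|_\infty^{\frac14}\|u\|_V^{\frac34}\ls\lambda^{\frac12}\|u\|_V,\label{l4}\\
\|uv\|_2&\ls\mu\,\kappa^{\frac1{25}}\|u\|_V\|v\|_V.\label{bil}
\end{align}
Moreover, $\|u\|_Z+\|u\|_6\ls\|u\|_{Y^1}$ for all $u\in Y^1$.
\end{lemma}

\begin{proof}
Let $\|u\|_V=\|v\|_V=1$. Approximate $u$ by a piecewise free solution, restarted whenever $e^{-it\Delta}u(t)$ has moved by $2^{-n}$. There are at most $4^n$ restarts. Taking differences of consecutive approximations, we obtain $u=\sum_{n\ge0}a_n$, where $a_n$ consists of $O(4^n)$ free solutions on disjoint intervals, with data in $L^2_\lambda$ of norm $O(2^{-n})$. In the same way $v=\sum_{l\ge0}b_l$.

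Applying Theorem~\ref{thm2}(a) to each piece gives $a_n=a_n'+a_n''$ with $\|a_n'\|_3\ls2^{-n/3}$ and $\|a_n''\|_4\ls2^{-n/2}|I|^{1/24}\lambda^{1/2}$. Hence $u=u'+u''$ with $\|u'\|_3\ls1$ and $\|u''\|_4\ls|I|^{1/24}\lambda^{1/2}$. By H\"older's inequality,
\[
\|u\|_4^4\le\int|u|^3(|u'|+|u''|)\le\|u\|_4^{\frac83}\|u\|_\infty^{\frac13}\|u'\|_3+\|u\|_4^3\|u''\|_4 .
\]
Since $\|u\|_4$ is finite and $\|u\|_\infty\ls\lambda^2$, this proves \eqref{l4}.

Theorem~\ref{thm2}(b) gives $\|a_nb_l\|_2\ls\mu\kappa^{1/20}$. On the other hand, by \eqref{l4} for each piece and by Bernstein's inequality,
\[
\|a_nb_l\|_2\ls2^{-\frac{n+l}2}\min\big((\lambda\mu)^{\frac12},\mu^2\big)\ls2^{-\frac{n+l}2}\mu\kappa^{-1}.
\]
Summing the smaller of the two bounds yields $\mu\kappa^{1/20}\log^2(2+\kappa^{-1})$, which implies \eqref{bil}.

Now let $u\in Y^1$ and $c_\lambda=\lambda\|u_\lambda\|_V$. By \eqref{l4} and Bernstein's inequality, $\|u_\lambda\|_q\ls\lambda^{1-6/q}c_\lambda$ for $q\ge4$. This gives the bound for $\|u\|_Z$. For $\lambda_1\le\dots\le\lambda_6$, H\"older's inequality with exponents $(12,6,6,6,6,4)$ gives $\int\prod|u_{\lambda_j}|\ls(\lambda_1/\lambda_6)^{1/2}\prod c_{\lambda_j}$. Hence $\|u\|_6^6\ls\sum c_\lambda^6$.
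\end{proof}

For $w\in V_\lambda$ with $\|w\|_V\ls1$ we put
\[
\omega(w)=\lambda^{-\frac12}\|w\|_4+|I|^{\frac14}.
\]
This quantity is bounded, by \eqref{l4}.

\begin{prop}\label{quad}
Let $w\in V_\lambda$ with $\|w\|_V\ls1$, and let $u_1,u_2,u_3\in Y^1$. Then for every $k$,
\begin{equation}\label{quadest}
\Big|\int_{I\times M}\bar w\,u_1\bar u_2u_3\Big|\ls_k\omega(w)^\theta\sum_{j=1}^3\sum_\mu\min\Big(1,\frac\mu\lambda\Big)^k\|P_\mu u_j\|_V\prod_{i\ne j}[u_i].
\end{equation}
\end{prop}

\begin{proof}
Write $\omega=\omega(w)$. We first show that for $v\in Y^1$
\begin{equation}\label{prod}
\sum_\mu\|wv_\mu\|_2\ls\omega^\theta[v].
\end{equation}
For all $\mu$ we have $\|wv_\mu\|_2\le\|w\|_4\|v_\mu\|_4\le\omega(\lambda/\mu)^{1/2}\|v\|_Z$. This handles the sum over $\mu>\lambda$. We also have $\|wv_\mu\|_2\ls\|v_\mu\|_{L^2L^\infty}\ls|I|^{1/4}\mu^{1/2}\|v\|_Z$. Thus $\|wv_\mu\|_2\ls\omega\kappa^{-1/2}\|v\|_Z$ for $\mu\le\lambda$. A geometric mean with \eqref{bil} gives $\|wv_\mu\|_2\ls\omega^\theta\kappa^{1/100}[v]$. Since $\sum_{\mu\le\lambda}\kappa^{1/100}\ls1$, we obtain \eqref{prod}.

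Now decompose $u_j=\sum P_{\mu_j}u_j$. Complex conjugates play no role, so we may assume $\mu_1\ge\mu_2,\mu_3$. If $\lambda<C_0\mu_1$, we apply Cauchy--Schwarz and then \eqref{prod} twice:
\[
\sum_{\mu_2,\mu_3}\|wP_{\mu_2}u_2\|_2\|P_{\mu_1}u_1P_{\mu_3}u_3\|_2\ls\omega^\theta[u_2]\,\|P_{\mu_1}u_1\|_V[u_3].
\]
If $\lambda\ge C_0\mu_1$, then by \eqref{orth} and by H\"older's inequality in $L^4$, each term is bounded by both
\[
C_{k'}\lambda^{-k'}\|P_{\mu_1}u_1\|_V\|u_2\|_{Y^1}\|u_3\|_{Y^1}\quad\text{and}\quad C\omega\lambda\|P_{\mu_1}u_1\|_V\|u_2\|_Z\|u_3\|_Z ,
\]
where $k'$ is arbitrary. We take a geometric mean and sum over the $O(\log^2\lambda)$ pairs $(\mu_2,\mu_3)$.
\end{proof}

Let $\mathcal I(F)(t)=\int_{t_0}^te^{i(t-s)\Delta}F(s)\,ds$, where $t_0$ is the left endpoint of $I$. Dualizing the $\ell^2$ sum in the definition of $V$ shows that
\[
\|P_\lambda\mathcal I(F)\|_V\ls\sup\Big\{\Big|\int_{I\times M}\bar wF\Big|:w\in V_\lambda,\ \|w\|_V\le1\Big\}.
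\]
So Proposition~\ref{quad} and Schur's test yield, for $s\ge1$,
\begin{equation}\label{tri}
\|\mathcal I(u_1\bar u_2u_3)\|_{Y^s}\ls_s\sum_{j=1}^3\|u_j\|_{Y^s}\prod_{i\ne j}[u_i].
\end{equation}
Since $[u]\ls\|u\|_{Y^1}$, and since also $\|\mathcal I(F)\|_{Y^1}\ls\|F\|_{L^1H^1}$, the local theory follows in the usual way.

\begin{prop}\label{local}
{\rm(i)} Every $\phi\in H^1$ has a neighbourhood on which \eqref{nls} has solutions in $Y^1([0,T])$, for some $T=T(\phi)>0$, depending analytically on the data. For $\phi=0$ one can take $T=1$.

{\rm(ii)} If $u,v$ are solutions with $Y^1(I)$ norms at most $B$, then $\|u-v\|_{Y^1}\ls_B\|u(t_0)-v(t_0)\|_{H^1}$. Solutions in $Y^1$ preserve $H^s$ regularity, mass and energy.

{\rm(iii)} For every $A>0$ there is $\eta=\eta(A)>0$ such that a solution $u\in Y^1(I)$ with $\sup_I\|u(t)\|_{H^1}\le A$ and $\|u\|_Z\le\eta$ satisfies $\|u\|_{Y^1}\ls A$.
\end{prop}

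\begin{proof}
(i) Let $r$ be small in terms of $\|\phi\|_{H^1}$. Choose $\mu$ with $\|\phi-S_\mu\phi\|_{H^1}<r$, and set $\ell=e^{it\Delta}S_\mu\phi$. For $\|u_0-\phi\|_{H^1}<r$ we solve the integral equation for $v=u-\ell$ in a ball of radius $Cr$ in $Y^1$. By \eqref{tri}, the terms at least quadratic in $v$ have Lipschitz constant $O(r^2+r\|\phi\|_{H^1})$. Since $\ell$ and $\nabla\ell$ are bounded, the other terms have size and Lipschitz constant $O_\phi(T)$ in $L^1H^1$; they vanish if $\phi=0$. For small $T$ we obtain a contraction which is polynomial in $(u_0,v)$. Its fixed point is therefore analytic in $u_0$.

(ii) By the additivity of $\|\cdot\|_Z^4$, we can split $I$ into $O_B(1)$ intervals on which $[u]+[v]$ is small in terms of $B$. On each of them \eqref{tri} gives the difference estimate. The proof of \eqref{tri} also works, uniformly in $R\ge1$, with the weight $\lambda\min(\lambda,R)^{s-1}$ in place of $\lambda^s$. Applying it on intervals where $[u]$ is small and letting $R\to\infty$ gives persistence of regularity. The conservation laws follow by approximation with smooth data.

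(iii) By \eqref{tri}, $y(t)=\|u\|_{Y^1([t_0,t])}$ satisfies $y\ls A+\eta^{2\theta}y^{3-2\theta}$, and $y(t_0)\ls A$. Each $u_\lambda$ is Lipschitz in time with values in $L^2$, so $y$ is continuous. The claim follows by a continuity argument.
\end{proof}

To pass to large data we use the theorem of Ryckman and Visan \cite{RV}. It states that for $U(0)\in\dot H^1(\R^4)$ the defocusing equation on $\R^4$ has a global solution $U\in C(\R;\dot H^1)$ with conserved energy, such that
\begin{equation}\label{rv}
\|U\|_{L^6(\R\times\R^4)}\le C(\|\nabla U(0)\|_{L^2}),
\end{equation}
where $C(\cdot)$ is nondecreasing, and such that $e^{-is\Delta}U(s)$ converges in $\dot H^1$ as $s\to\pm\infty$.

\begin{prop}\label{large}
For every $A>0$ there are an integer $K$ and $\tau>0$ with the following property. If $|I|\le\tau$ and $u\in Y^1(I)$ solves the defocusing equation with $\sup_I\|u(t)\|_{H^1}\le A$, then $\|u\|_Z^4\le K\eta(A)^4$.
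\end{prop}

\begin{proof}
Suppose that for a given $K$ no such $\tau$ exists. We will show that $K\ls1$. In this proof implicit constants may depend on $A$, but they do not depend on $K$ unless this is indicated. We pass to subsequences without comment.

By assumption there are solutions $u_n$ on $I_n=[0,\tau_n]$, with $\tau_n\to0$ and $H^1$ norms at most $A$, such that $I_n$ splits into $K$ intervals $I_n^j$ with $\|u_n\|_{Z(I_n^j)}=\eta$. By Proposition~\ref{local}(iii),
\begin{equation}\label{ybound}
\|u_n\|_{Y^1(I_n^j)}\ls1,\qquad\|u_n\|_{Y^1(I_n)}\ls K.
\end{equation}

\emph{Step 1: a bubble in each interval.} Fix $j$, and take norms over $I_n^j\times M$. By \eqref{l4} and \eqref{ybound}, $\sum_\lambda\lambda\|P_\lambda u_n\|_4^2\ls1$. As $\|u_n\|_Z=\eta$, there is $\lambda=\lambda_n^j$ with $\lambda^{1/2}\|P_\lambda u_n\|_4\gs1$. The Sobolev embedding $H^1\subset L^4$ then forces $|I_n^j|\gs\lambda^{-2}$, so $\lambda_n^j\to\infty$. Since $\tau_n\to0$, the first inequality in \eqref{l4} gives $\|P_\lambda u_n\|_\infty\gs\lambda$ for large $n$.

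The equation implies $|\partial_tP_\lambda u_n|\ls\lambda^3$. Hence there are a point $z_n^j$ and an interval $E_n^j\subset I_n^j$ of length $\sim\lambda^{-2}$ on which $|P_\lambda u_n(t,z_n^j)|\gs\lambda$. By \eqref{ker}, the region outside the ball $B(z_n^j,R/\lambda)$ contributes $O(\lambda R^{-1}\|u_n(t)\|_{L^4})$ to this value. So for some $R=R(A)$, Cauchy--Schwarz gives
\begin{equation}\label{bubble}
\int_{B(z_n^j,R/\lambda_n^j)}|u_n(t)|^2\gs(\lambda_n^j)^{-2},\qquad t\in E_n^j .
\end{equation}

Let $t_n^j$ be the midpoint of $E_n^j$. We may assume that for all $j,k$ each term in
\[
|\log(\lambda_n^j/\lambda_n^k)|+(\lambda_n^j)^2|t_n^j-t_n^k|+\lambda_n^jd(z_n^j,z_n^k)
\]
has a limit in $[0,\infty]$. Call $j$ and $k$ equivalent if all three limits are finite. We will bound the size of each class, and then the number of classes.

\emph{Step 2: the size of a class.} Fix a class, and let $(\lambda_n,t_n,z_n)$ be the parameters of one of its members. Identify $T_{z_n}M$ isometrically with $\R^4$, and put
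\[
e_n(X)=\exp_{z_n}(X/\lambda_n),\qquad U_n(s,X)=\lambda_n^{-1}u_n(t_n+\lambda_n^{-2}s,e_n(X)).
\]
The intervals $\lambda_n^2(I_n-t_n)$ converge to an interval with interior $\Lambda=(s_-,s_+)$, where $-\infty\le s_-<0<s_+\le\infty$. The function $U_n$ solves \eqref{nls} for a rescaled metric, and these metrics converge to the Euclidean one in $C^\infty_{loc}$. The sequence $U_n$ is bounded in $L^\infty H^1_{loc}$, and $\partial_sU_n$ is bounded in $L^\infty H^{-1}_{loc}$. We may therefore assume that $U_n\to U$ in $L^2_{loc}(\R^4)$, locally uniformly on $\Lambda$. The limit solves the Euclidean equation in distributions and satisfies $\|\nabla U(s)\|_{L^2}+\|U(s)\|_{L^4}\ls1$. By \eqref{ybound} and Lemma~\ref{transfer}, it lies in $L^6(\Lambda\times\R^4)$.

Let $\tilde U$ be the global solution with data $U(0)$. The cubic terms of $U$ and $\tilde U$ lie in $L^\infty L^{4/3}$, so the endpoint Strichartz estimate \cite{KT} shows that $U-\tilde U\in L^3_{s,X}$ locally in time. On an interval starting at a time where $U$ and $\tilde U$ agree, we then have
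\[
\|U-\tilde U\|_{L^3}\ls(\|U\|_{L^6}^2+\|\tilde U\|_{L^6}^2)\|U-\tilde U\|_{L^3}.
\]
Thus $U=\tilde U$ on $\Lambda$, and \eqref{rv} gives $\|U\|_{L^6}\ls1$, with a constant independent of $K$.

For $j$ in the class let $\ell_j=\lim\lambda_n^j/\lambda_n$. The intervals $\lambda_n^2(E_n^j-t_n)$ converge to nonoverlapping intervals $E^j$ of length $\sim\ell_j^{-2}$. By \eqref{bubble}, there is a ball of radius $2R/\ell_j$ on which $\int|U(s)|^2\,dX\gs\ell_j^{-2}$ for all $s$ in the interior of $E^j$. H\"older's inequality gives $\int_{E^j}\int_{\R^4}|U|^6\gs1$. Hence the class has $O(1)$ elements.

The same lower bound at $s=0$ gives $\|U(0)\|_{L^4}\gs1$. By conservation of energy and the Sobolev inequality, $\|\nabla U(s)\|_{L^2}\gs1$ for all $s$. So $\phi_-=\lim_{s\downarrow s_-}e^{-is\Delta}U(s)$, which exists in $\dot H^1$, satisfies $\|\nabla\phi_-\|_{L^2}\gs1$. Choose $\varphi\in C_0^\infty(\R^4)$ with
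\begin{equation}\label{test}
\|\nabla\varphi\|_{L^2}=1,\qquad|\la\nabla\phi_-,\nabla\varphi\ra|\gs1 .
\end{equation}

\emph{Step 3: each class can be detected at time zero.} For $\chi\in C_0^\infty(\R^4)$ let $\chi_n=\lambda_n\,\chi\circ e_n^{-1}$, which is a function on $M$ for large $n$. Put $v_n(t)=e^{i(t-t_n)\Delta}\varphi_n$. We claim that
\begin{equation}\label{detect}
\la u_n(0),v_n(0)\ra_{H^1}\to\la\nabla\phi_-,\nabla\varphi\ra .
\end{equation}

By the compactness argument of Step 2, the rescalings of $v_n$ converge to $e^{is\Delta}\varphi$. Also $\|v_n(t)\|_{H^1}=\|\varphi_n\|_{H^1}\to1$. Expanding the square, we find that whenever $s_n\to s\in\R$,
\begin{equation}\label{strong}
\|v_n(t_n+\lambda_n^{-2}s_n)-\chi_n\|_{H^1}\to\|\nabla(e^{is\Delta}\varphi-\chi)\|_{L^2}.
\end{equation}
Fix $s\in(s_-,0)$ and let $T_n=t_n+\lambda_n^{-2}s$. Approximating $e^{is\Delta}\varphi$ by $\chi$ in \eqref{strong}, we get
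\[
\la u_n(T_n),v_n(T_n)\ra_{H^1}\to\la\nabla e^{-is\Delta}U(s),\nabla\varphi\ra .
\]
In view of the equation, \eqref{detect} will follow once we show that
\begin{equation}\label{extinct}
\lim_{s\downarrow s_-}\limsup_{n\to\infty}\Big|\int_0^{T_n}\!\!\int_M|u_n|^2u_n\,\overline{(1-\Delta)v_n}\Big|=0 .
\end{equation}

For $p=1,2$, the $L^p$ norms of $\varphi_n$ and $\Delta\varphi_n$ are $O_\varphi(\lambda_n^{1-4/p})$ and $O_\varphi(\lambda_n^{3-4/p})$ respectively. In particular
\begin{equation}\label{env}
\|P_\lambda\varphi_n\|_{H^1}\ls_\varphi2^{-|l|},\qquad\lambda=2^l\lambda_n .
\end{equation}
So $P_\lambda(1-\Delta)v_n=\lambda2^{-|l|}w_{n,l}$, where $w_{n,l}\in V_\lambda$ and $\|w_{n,l}\|_V\ls_\varphi1$. By Proposition~\ref{quad} and \eqref{ybound}, the integral in \eqref{extinct} is at most
\[
C_{K,\varphi}\sum_l2^{-|l|}\omega(w_{n,l})^\theta,
\]
with $\omega$ computed on $[0,T_n]$. It therefore suffices to treat each fixed $l$. If $s_->-\infty$, Bernstein's inequality gives
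\[
\lambda^{-\frac12}\|w_{n,l}\|_4\ls_\varphi(\lambda^2T_n)^{\frac14}\to(4^l(s-s_-))^{\frac14}.
\]
If $s_-=-\infty$, then \eqref{decay} gives $\|w_{n,l}\|_\infty\ls_{l,\varphi}\lambda^2|s|^{-1/2}$ on $[0,T_n]$. By \eqref{l4},
\[
\lambda^{-\frac12}\|w_{n,l}\|_4\ls_{l,\varphi}\tau_n^{\frac1{24}}+|s|^{-\frac18}.
\]
In both cases \eqref{extinct} follows.

\emph{Step 4: the number of classes.} Denote by primes the objects attached to a second class. We claim that
\[
\la v_n(0),v_n'(0)\ra_{H^1}=\la v_n(t_n'),\varphi_n'\ra_{H^1}\to0 .
\]
If $|\log(\lambda_n/\lambda_n')|\to\infty$, this follows from \eqref{env}. Suppose next that $\lambda_n/\lambda_n'$ has a finite positive limit and $\lambda_n^2|t_n-t_n'|\to\infty$. By \eqref{env} it suffices to consider $P_\lambda v_n$ with $\lambda=2^l\lambda_n$ and $l$ fixed. Its contribution is $O((\lambda_n^2|t_n-t_n'|)^{-1/2})$ by \eqref{decay}. In the remaining case $\lambda_n^2(t_n'-t_n)$ is bounded and $\lambda_nd(z_n,z_n')\to\infty$. Then $\chi_n$ and $\varphi_n'$ have disjoint supports for large $n$, and the claim follows from \eqref{strong}.

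Thus the functions $v_n(0)$, one for each class, are asymptotically orthonormal in $H^1(M)$. Since $\|u_n(0)\|_{H^1}\le A$, Bessel's inequality together with \eqref{test} and \eqref{detect} shows that there are $O(1)$ classes. By Step 2 we conclude that $K\ls1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By time reversal we consider only $t\ge0$. In the defocusing case the conservation laws give $\|u(t)\|_{H^1}\le A$ on the maximal interval $[0,T^*)$, with $A$ depending only on $\|u_0\|_{H^1}$. By Propositions~\ref{large} and \ref{local}(iii), $\|u\|_{Y^1(I)}\ls KA$ for every compact $I\subset[0,T^*)$ with $|I|\le\tau$.

Suppose that $T^*<\infty$. Then $\sum_\lambda\lambda^2\sup_{t<T^*}\|u_\lambda(t)\|_{L^2}^2<\infty$. As each $u_\lambda$ is Lipschitz in time, $u(t)$ converges in $H^1$ as $t\uparrow T^*$. Proposition~\ref{local}(i) then extends the solution, which is a contradiction. So $T^*=\infty$, and the $Y^1$ norm of $u$ on unit intervals is bounded in terms of $A$. The remaining assertions follow from Proposition~\ref{local}(i),(ii).

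In the focusing case, the conservation laws and the Sobolev inequality keep the $H^1$ norm of a small solution small. We can therefore iterate Proposition~\ref{local}(i) with $\phi=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Define the spaces on $N$ in the same way. Fix a nonzero Schwartz function $\phi$ on $\R$ with Fourier support in $[-1,1]$. Applying \eqref{l4}, \eqref{bil} and \eqref{prod} on $\R\times N$ to functions of the form $(e^{it\partial_x^2}\phi)(x)\,u(t,y)$, we see that these estimates hold on $N$. The proofs of \eqref{quadest} and \eqref{tri} then apply on $N$ without change.

On $N$, Bernstein's inequality gives $\|u_\lambda\|_\infty\ls\lambda^{3/2}\|u_\lambda\|_V$ and $\|u_\lambda\|_4\ls|I|^{1/4}\lambda^{3/4}\|u_\lambda\|_V$. Combined with \eqref{l4}, this yields
\[
\lambda^{-\frac12}\|u_\lambda\|_4\ls\min\big(|I|^{\frac1{24}}+\lambda^{-\frac18},(|I|\lambda)^{\frac14}\big)\|u_\lambda\|_V\ls|I|^{\frac1{24}}\|u_\lambda\|_V .
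\]
Hence $[u]\ls|I|^{\theta/24}\|u\|_{Y^1}$. By \eqref{tri}, the integral equation defines a contraction on a ball of radius $CA$ in $Y^1([0,T])$, with $T$ depending only on $A$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}

Fix $\mu$ and set $h=c/(2\mu)$, so that \eqref{s4} and \eqref{s3} hold for $S_{2\mu}$ and $S'_{2\mu}$ on each of the intervals $I_j=[jh,(j+1)h)$. For $F$ supported in $[0,1]\times M$ let $F_j=\mathbf 1_{I_j}(t)F$, and write
\[
Tg=e^{it\Delta}S_{2\mu}g,\qquad T^*F=\int e^{-it\Delta}S_{2\mu}F(t)\,dt .
\]
We divide $I_j$ into $\mu$ equal intervals $J$, so that $|J|\sim\mu^{-2}$. We divide $\R$ into the intervals $Q_p=[p,p+1)$, $p\in\Z$. Finally, we divide $M'$ into measurable sets $B\subset B(y_B,\mu^{-1})$, where $\{y_B\}$ is a maximal $\mu^{-1}$-separated set. Let
\[
\|F_j\|_*=\sum_p\|F_j\|_{\ell^2_J\ell^{6/5}_BL^1(J\times Q_p\times B)} .
\]

We need two lemmas. The first one measures the interaction of two time intervals. It uses nothing about the flow on $M'$ between them except unitarity.

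\begin{lemma}\label{inter}
For all $j,k$ we have
\begin{align}
|\la T^*F_j,T^*G_k\ra|&\ls\Big(\frac\mu{\la j-k\ra}\Big)^{\frac25}\|F_j\|_{L^{10/7}}\|G_k\|_{L^{10/7}},\label{i1}\\
|\la T^*F_j,T^*G_k\ra|&\ls\frac{\mu^4}{\la j-k\ra}\|F_j\|_*\|G_k\|_* .\label{i2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $F$ and $G$ are bounded and compactly supported. Let $F_{j,p}=\mathbf 1_{Q_p}(x)F_j$. The Fourier transform in $x$ of $T^*F_{j,p}$ is $e^{-ip\xi+ijh\xi^2}A_p(\xi)$, where
\[
A_p(\xi)=\psi\Big(\frac\xi{2\mu}\Big)\int_{I_j}e^{-it\Delta'}S'_{2\mu}\Big(\int e^{-i(x-p)\xi+i(t-jh)\xi^2}F_{j,p}(t,x,\cdot)\,dx\Big)dt
\]
takes values in $L^2(M')$. Each derivative $\partial_\xi^nA_p$ is a finite sum of expressions of the same form. In these, $\psi(\xi/2\mu)$ is replaced by a bounded function supported in $|\xi|\le4\mu$, and $F_{j,p}$ is multiplied by powers of the bounded functions $x-p$ and $\mu(t-jh)$. Put
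\[
\alpha_p(\xi)=\sum_{n\le2}\|\partial_\xi^nA_p(\xi)\|_{L^2(M')},
\]
and define $\beta_q$ in the same way from $G_{k,q}$.

By Plancherel's theorem, $\la T^*F_{j,p},T^*G_{k,q}\ra$ is an oscillatory integral in $\xi$ with phase $\Phi=(q-p)\xi+(j-k)h\xi^2$. Note that $|\Phi''|\le2$. We integrate by parts twice using the operator $(1+\Phi'^2)^{-1}(1-i\Phi'\partial_\xi)$, which fixes $e^{i\Phi}$. This gives
\begin{equation}\label{amalgam}
|\la T^*F_j,T^*G_k\ra|\ls\sum_{p,q}\int W_{p,q}(\xi)\,\alpha_p(\xi)\beta_q(\xi)\,d\xi,
\end{equation}
where $W_{p,q}(\xi)=\mathbf 1_{|\xi|\le4\mu}\la q-p+2(j-k)h\xi\ra^{-2}$. This weight satisfies
\begin{equation}\label{weight}
\sum_pW_{p,q}(\xi)\ls1,\qquad\sum_qW_{p,q}(\xi)\ls1,\qquad\int W_{p,q}\,d\xi\ls\frac\mu{\la j-k\ra}.
\end{equation}

We prove \eqref{i1}. For fixed $\xi$ apply the dual of the $L^{10/3}$ bound in \eqref{s3}. Then use Minkowski's inequality and the Hausdorff--Young inequality in $x$. The result is
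\[
\|\alpha_p\|_{L^{10/3}_\xi}\ls a_p:=\|F_{j,p}\|_{L^{10/7}},\qquad\|\beta_q\|_{L^{10/3}_\xi}\ls b_q:=\|G_{k,q}\|_{L^{10/7}}.
\]
Omitting the terms which vanish, we write
\[
\alpha_p\beta_q=(\alpha_pa_p^{-4/7})\,(\beta_qb_q^{-4/7})\,(a_pb_q)^{4/7}.
\]
We apply H\"older's inequality in \eqref{amalgam} with exponents $(\frac{10}3,\frac{10}3,\frac52)$, with respect to the weight $W$. By \eqref{weight} the three factors are bounded, up to constants, by
\[
\Big(\sum_pa_p^{10/7}\Big)^{\frac3{10}},\qquad\Big(\sum_qb_q^{10/7}\Big)^{\frac3{10}},\qquad\Big(\frac\mu{\la j-k\ra}\sum_pa_p^{10/7}\sum_qb_q^{10/7}\Big)^{\frac25}.
\]
Their product is the right hand side of \eqref{i1}.

For \eqref{i2}, let $v=e^{it\Delta'}S'_{2\mu}g$ with $g\in L^2(M')$. Since $v=S'_{4\mu}v$, the kernel bound for $S'_{4\mu}$ gives $\|v(t)\|_{\ell^6_BL^\infty(B)}\ls\mu^{1/2}\|v(t)\|_{L^6}$. The function $\mu^{-2}\partial_tv$ has the same form as $v$, with data of norm $O(\|g\|_{L^2})$. Moreover,
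\[
\sup_{t\in J}|v(t,y)|\ls\mu^2\int_J\big(|v(t,y)|+\mu^{-2}|\partial_tv(t,y)|\big)\,dt .
\]
By Minkowski's inequality, Cauchy--Schwarz in $t$ and the $L^2L^6$ bound in \eqref{s3}, we obtain on $I_j$
\[
\|v\|_{\ell^2_J\ell^6_BL^\infty(J\times B)}\ls\mu^{\frac32}\|g\|_{L^2}.
\]
By duality, $\sum_p\sup_\xi\alpha_p(\xi)\ls\mu^{3/2}\|F_j\|_*$, and similarly for $\beta_q$. Inserting this and the last bound of \eqref{weight} into \eqref{amalgam} proves \eqref{i2}.
\end{proof}

The second lemma is a local smoothing estimate on the boxes $J\times B$.

\begin{lemma}\label{smooth}
Let $\lambda\ge\mu\gg1$, and let $w=e^{it\Delta'}g$, where $g\in L^2(M')$ has spectrum in a region $\sqrt{-\Delta'}\sim\lambda$. Then for all $J$ and $B$,
\[
\|w\|_{L^2(J\times B)}^2\ls\mu^{-2}\kappa\|g\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Let $\|g\|_{L^2}=1$, $r=d(\cdot,y_B)$ and $B^*=\{r\le2/\mu\}$. On a ball of fixed small radius about $y_B$, the function $r^2/2$ is smooth and has Hessian $\mathrm{Id}+O(r^2)$. There the function $b=(\mu^{-2}+r^2)^{1/2}$ satisfies $\nabla^2b\ge(\mu^{-2}b^{-3}-Cr)\,\mathrm{Id}$. Multiplying $b$ by a cutoff at that fixed scale, we obtain $a\in C_0^\infty(M')$ with
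\[
|\nabla a|\ls1,\qquad|\Delta'^2a|\ls\mu^3,\qquad\nabla^2a\ge(c'\mu\mathbf 1_{B^*}-C)\,\mathrm{Id},
\]
for some $c'>0$. We integrate over $J$ the virial identity
\[
\frac d{dt}\,2\,\mathrm{Im}\int\bar w\,\nabla a\cdot\nabla w=\int4\nabla^2a(\nabla w,\nabla\bar w)-(\Delta'^2a)|w|^2 .
\]
This gives $\mu\int_{J\times B^*}|\nabla w|^2\ls\lambda+\mu^{-2}(\lambda^2+\mu^3)$, and hence
\[
\lambda^{-2}\int_{J\times B^*}|\nabla w|^2\ls\mu^{-2}\kappa .
\]
The same bound holds for $\tilde w=-\lambda^2\Delta'^{-1}w$. Let $\zeta$ be a cutoff supported in $B^*$, with $0\le\zeta\le1$, $\zeta=1$ on $B$ and $|\nabla\zeta|\ls\mu$. Then
\[
\int_{J\times M'}\zeta|w|^2=\lambda^{-2}\int_{J\times M'}\nabla(\zeta\bar w)\cdot\nabla\tilde w\ls\lambda^{-2}\int_{J\times B^*}|\nabla w||\nabla\tilde w|+|J|\frac\mu\lambda\ls\mu^{-2}\kappa .\qedhere
\]
\end{proof}

We now prove the theorem. For $|j-k|\ge2$, the bound \eqref{decay} gives
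\[
|\la T^*F_j,T^*G_k\ra|\ls\mu^3\Big(\frac\mu{|j-k|}\Big)^{\frac12}\|F_j\|_{L^1}\|G_k\|_{L^1}.
\]
Interpolating this with \eqref{i1}, with weights $\frac16$ and $\frac56$ respectively, we find
\[
|\la T^*F_j,T^*G_k\ra|\ls\mu^{\frac{11}{12}}|j-k|^{-\frac5{12}}\|F_j\|_{L^{4/3}}\|G_k\|_{L^{4/3}}.
\]
The $\ell^2$ norm of $|l|^{-5/12}$ over $2\le|l|\le\tau/h$ is $O((\tau\mu)^{1/12})$. So Young's inequality yields, for $0<\tau\le1$,
\begin{equation}\label{middle}
\sum_{2\le|j-k|\le\tau/h}|\la T^*F_j,T^*F_k\ra|\ls\mu\,\tau^{\frac1{12}}\|F\|_{L^{4/3}}^2 .
\end{equation}

\emph{Part} (a). We may take $I=[0,\tau]$. Let $F$ be supported in $I\times M$, and expand $\|T^*F\|_{L^2}^2=\sum_{j,k}\la T^*F_j,T^*F_k\ra$. By \eqref{s4}, the terms with $|j-k|\le1$ contribute at most $C\sum_j\|F_j\|_{L^{3/2}}^2\le C\|F\|_{L^{3/2}}^2$. All other terms appear in \eqref{middle}. Thus
\[
\|T^*F\|_{L^2}\ls\|F\|_{L^{3/2}}+\mu^{\frac12}\tau^{\frac1{24}}\|F\|_{L^{4/3}} .
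\]
The dual of an intersection is the sum of the duals, and $Tf=e^{it\Delta}f$ for $f\in L^2_\mu$. So this is (a), with $\mu$ in place of $\lambda$. The proof of \eqref{l4} used only (a), so that estimate is now available.

\emph{Part} (b). Let $\|f\|_{L^2}=\|g\|_{L^2}=1$, and put $u=e^{it\Delta}f$ and $v=e^{it\Delta}g=Tg$. If $\lambda\ls\mu$ the claim follows from \eqref{l4}, and if $\mu\ls1$ it follows from Bernstein's inequality. We may therefore assume that $\kappa$ is small. Set
\[
L=\kappa^{-\frac19},\qquad\nu=L\mu,
\]
so that $4\mu\le\nu<\lambda/2$. We split $f$ by a sharp cutoff in the frequency $\xi$ dual to $x$, and consider the two parts separately.

\emph{Case i) $|\xi|>\nu$ on the spectrum of $f$.} Let $f_1,g_1\in L^2(\R)$ have frequencies $|\xi_1|>\nu$ and $|\xi_2|\le2\mu$. The map $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,\xi_1^2+\xi_2^2)$ is injective on this region, and its Jacobian has modulus at least $\nu$. Plancherel's theorem gives the classical bound
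\[
\|e^{it\partial_x^2}f_1\,e^{it\partial_x^2}g_1\|_{L^2(\R^2)}^2\ls\nu^{-1}\|f_1\|_{L^2}^2\|g_1\|_{L^2}^2 .
\]
By expansion in an orthonormal basis, it extends to functions with values in $L^2(M')$. Since $e^{it\Delta'}$ is unitary, Bernstein's inequality on $M'$ yields
\[
\|uv\|_{L^2}^2\ls\mu^3\iint\|u(t,x)\|_{L^2(M')}^2\|v(t,x)\|_{L^2(M')}^2\,dx\,dt\ls\frac{\mu^3}\nu=\mu^2\kappa^{\frac19}.
\]

\emph{Case ii) $|\xi|\le\nu$ on the spectrum of $f$.} Then $\sqrt{-\Delta'}\sim\lambda$ on the spectrum of $f$. By duality it suffices to bound $\|T^*F\|_{L^2}$ for $F=\bar uG$, where $G$ is supported in $[0,1]\times M$ and $\|G\|_{L^2}=1$. We claim that
\begin{equation}\label{star}
\|F_j\|_*\ls L\mu^{-1}\kappa^{\frac16}\|G_j\|_{L^2}.
\end{equation}
By H\"older's inequality, $\|F_j\|_*\le\|d_p\|_{\ell^2_p}\|G_j\|_{L^2}$, where
\[
d_p=\sup_{J\subset I_j}\|u\|_{\ell^3_BL^2(J\times Q_p\times B)} .
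\]
To estimate $d_p$, write
\[
u(t)=e^{i(t-jh)\partial_x^2}\psi(D_x/\nu)\sum_qw_q(t),\qquad w_q(t)=e^{i(t-jh)\Delta'}\mathbf 1_{Q_q}(x)u(jh).
\]
For $|t|\le h$ and $|x|\ge8L$, two integrations by parts show that the kernel of $e^{it\partial_x^2}\psi(D_x/\nu)$ is $O(|x|^{-2})$. This operator therefore maps $L^2(Q_q)$ to $L^2(Q_p)$ with norm $\ls(1+|p-q|/L)^{-2}$.

Let $m_q=\|\mathbf 1_{Q_q}u(jh)\|_{L^2(M)}$. The numbers $\|w_q\|_{L^2(J\times\R\times B)}$ have $\ell^2_B$ norm $\ls\mu^{-1}m_q$, by conservation of mass. They have $\ell^\infty_B$ norm $\ls\mu^{-1}\kappa^{1/2}m_q$, by Lemma~\ref{smooth} applied for each $x$. So their $\ell^3_B$ norm is $\ls\mu^{-1}\kappa^{1/6}m_q$, and consequently
\[
d_p\ls\mu^{-1}\kappa^{\frac16}\sum_q\Big(1+\frac{|p-q|}L\Big)^{-2}m_q .
\]
Since $\sum m_q^2=1$, Young's inequality proves \eqref{star}.

Now let $\tau=(\mu/\lambda)^{24}$ and expand $\|T^*F\|_{L^2}^2$ as before. By \eqref{l4}, $\|F\|_{L^{4/3}}\le\|u\|_{L^4}\ls\lambda^{1/2}$. By \eqref{middle}, the terms with $2\le|j-k|\le\tau/h$ thus contribute at most
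\[
C\mu\lambda\tau^{\frac1{12}}\le C\mu^2\kappa .
\]
For the remaining terms, \eqref{i2} and \eqref{star} give
\[
|\la T^*F_j,T^*F_k\ra|\ls\frac{\mu^2L^2\kappa^{\frac13}}{\la j-k\ra}\|G_j\|_{L^2}\|G_k\|_{L^2}.
\]
Here $l=j-k$ satisfies $|l|\le1$ or $\tau/h<|l|\le1/h$. The sum of $\la l\ra^{-1}$ over this range is
\[
\ls1+\min\Big(\log\frac1\tau,\log\frac1h\Big)\ls\log\frac1\kappa .
\]
As $\sum_j\|G_j\|_{L^2}^2=1$ and $L^2\kappa^{1/3}=\kappa^{1/9}$, we arrive at
\[
\|T^*F\|_{L^2}^2\ls\mu^2\kappa^{\frac19}\log\frac1\kappa\ls\mu^2\kappa^{\frac1{10}} .
\]
Together with Case i) this proves (b), and the proof of Theorem~\ref{thm2} is complete.\qed

\end{document}
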